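\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\obs}{\mathit{obs}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Behavioural pseudometrics for one-sided representations\\ of stationary processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A one-sided representation of a stationary process is a formula $X_t=f(\xi_t,\xi_{t-1},\dots)$ in which the $\xi_t$ are independent and identically distributed. The problem of deciding which processes have one goes back to Wiener and Rosenblatt. Wiener's candidate, triviality of the past tail, is known to fail because it does not even give a two-sided representation.

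We study the problem with a behavioural pseudometric, the fixpoint of a discounted optimal transport functional. A process has a one-sided representation by innovations if and only if the mean distance between two independent pasts vanishes as the discount factor tends to $1$. The same construction shows that every absolutely regular process on a countable alphabet has a one-sided representation. In the other direction, we exhibit a finite-valued process, isomorphic to fair coin tossing, that has none, and a real-valued $1$-dependent process that has none.
\end{abstract}

\section{Introduction}

A basic way to describe a stationary process $X=(X_t)_{t\in\mathbb Z}$ is to write it as the output of a time-invariant device fed with independent noise:
\begin{equation}\label{eq:rep}
X_t=f(\xi_t,\xi_{t-1},\xi_{t-2},\dots).
\end{equation}
Such a \emph{one-sided representation} is a nonlinear counterpart of Wold's moving average. It is also the standing assumption of a large part of time series analysis~\cite{Wu05}. Wiener~\cite{Wiener58} and Rosenblatt~\cite{Rosenblatt59} asked which processes have one. By Kolmogorov's zero-one law the past tail of $X$ must be trivial, and Wiener conjectured that this is enough.

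The conjecture holds for countable Markov chains~\cite{Rosenblatt60}. Sufficient conditions are known for more general Markov processes~\cite{Hanson63}, and for processes whose transition probabilities depend weakly on the remote past~\cite{Comets02,Bressaud06}. One-sided codings onto independent processes and onto Markov chains are studied in~\cite{OW75,Propp91}. In general the conjecture is false~\cite{Rosenblatt09}. Indeed, the processes of Ornstein~\cite{Ornstein73} and Kalikow~\cite{Kalikow82} have trivial tails and cannot be represented even if $f$ may read the future of the noise.

The two-sided problem is well understood. A finite-valued process has a two-sided representation exactly when it is very weak Bernoulli, and absolute regularity ($\beta$-mixing) implies this~\cite{FO70,Shields96}. What is left of Wiener's problem is the role of the direction of time. Does a finite-valued process with a two-sided representation always have a one-sided one? Does absolute regularity give one? What replaces Wiener's criterion?

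The closest earlier work concerns filtrations. Vershik's standardness criterion~\cite{Vershik95,ES01} uses iterated transport distances to decide whether a filtration can be produced from independent innovations, with no requirement of stationarity. Hoffman and Rudolph~\cite{HR02a} found a stationary criterion, for isomorphism with a one-sided Bernoulli shift, in the class of uniformly $p$-to-one endomorphisms. They also built an endomorphism with a Bernoulli natural extension and a non-standard filtration~\cite{HR02b}. Non-standardness only excludes representations in which the noise says nothing about the future of $X$ beyond what the past of $X$ says. In~\eqref{eq:rep} the noise may decide parts of the future arbitrarily far in advance.

Our tool comes from the theory of probabilistic transition systems. Chen, Clerc and Panangaden~\cite{CCP23}, building on~\cite{DGJP04,vBW05}, measure how differently two states behave by iterating a discounted transport functional on continuous pseudometrics until it reaches a fixpoint. They do this once with transition kernels and once with laws of trajectories. We apply the idea to the \emph{pasts} of a stationary process, using the additive form of the functional from~\cite{FPP04}. The discount factor $c$ then gains a second meaning. If a reference copy of the process is restarted from fresh noise with probability $1-c$ at each step, the mean of the fixpoint is the error with which the true process can follow that copy.

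We obtain the following answers, which to our knowledge are new.
\begin{enumerate}
\item A process has a one-sided representation \emph{by innovations} if and only if the mean behavioural distance between two independent pasts tends to $0$ as $c\to1$. It has a one-sided representation of any kind if and only if the same holds in some Markov model of it (Theorem~\ref{thm:criterion}).
\item Every absolutely regular process on a countable alphabet has a one-sided representation, whatever its mixing rate (Theorem~\ref{thm:beta}).
\item There is a finite-valued process, finitarily isomorphic to fair coin tossing, with no one-sided representation (Theorem~\ref{thm:finite}). There is also a real-valued $1$-dependent process with none (Theorem~\ref{thm:dependent}), so countability cannot be dropped in the previous item.
\end{enumerate}

\paragraph*{Organization of the paper:} Section~\ref{sec:background} collects background material, and Section~\ref{sec:processes} defines representations and models. The pseudometric is introduced in Section~\ref{sec:functional} and turned into a representation in Section~\ref{sec:representations}. Section~\ref{sec:trajectories} treats absolutely regular processes by comparing whole trajectories. Section~\ref{sec:negative} contains the two counterexamples.

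\section{Mathematical background}\label{sec:background}

Intervals of times are intervals of integers, and $Z_I$ stands for $(Z_t)_{t\in I}$. The notations $Z_{\le t}$ and $Z_{>t}$ are read in the same way. We write $\|\mu-\nu\|=\sup_B|\mu(B)-\nu(B)|$. A Markov kernel between standard Borel spaces can be realized by a measurable function of its argument and of an independent uniform variable, and one uniform variable can be split into countably many. We use both facts without comment. The two lemmas of this section are proved in Appendix~\ref{app}.

\subsection{Optimal transport}\label{sec:ot}

Let $E$ be Polish and let $m\le1$ be a continuous pseudometric on $E$. For probability measures $\mu,\nu$ on $E$, put
\[
W(m)(\mu,\nu)=\min_\gamma\int m\,\dee\gamma ,
\]
where $\gamma$ runs over the couplings of $\mu$ and $\nu$. By the gluing lemma, $W(m)$ is a pseudometric. It is jointly continuous for weak convergence, and an optimal coupling can be chosen as a measurable function of $(\mu,\nu)$; see Theorem~5.20 and Corollary~5.22 of~\cite{Villani08}.

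\subsection{Making a kernel continuous}

Our kernels will only be measurable. A standard change of topology lets us work with continuous pseudometrics all the same.

\begin{lemma}\label{lem:topology}
Let $E$ be a standard Borel space, $P$ a Markov kernel on $E$ and $\obs:E\to[0,1]$ a Borel map. There is a Polish topology on $E$, with the given Borel sets, for which $\obs$ is continuous and $x\mapsto P(x)$ is weakly continuous.
\end{lemma}

\subsection{Two-source extractors}

The next lemma is needed only in Section~\ref{sec:negative}. It is a variant of the observation of Chor and Goldreich~\cite{CG88} that a random function extracts randomness from two independent sources. Binary words are added coordinatewise modulo~$2$.

\begin{lemma}\label{lem:extractor}
Let $\ell\ge7$ be an integer, $F=4^\ell$, $M=3F^7$ and $\Gamma=\{0,1\}^{7\ell}$. There is a map $g:\{0,1\}^M\times\{0,1\}^F\to\Gamma$ with the following property. Let $\sigma$ and $\rho$ be sub-probability measures on $\{0,1\}^M\times\Gamma$ and $\{0,1\}^F\times\Gamma$ such that
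\[
\sigma(\{a\}\times\Gamma)\le s\ \text{ for all }a,\qquad \rho(\{y\}\times\Gamma)\le2^{-F/2}\ \text{ for all }y .
\]
Then
\[
(\sigma\otimes\rho)\big\{((a,p),(y,q)):\ g(a,y)=p+q\big\}\le F^{-3}+4F^4s .
\]
\end{lemma}

\section{The processes we consider: stationary sequences}\label{sec:processes}

\subsection{Representations}

Throughout, $X=(X_t)_{t\in\mathbb Z}$ is strictly stationary with values in $[0,1]$. This covers every standard Borel alphabet, since the notions below are unchanged by a Borel embedding. A \emph{noise} is an i.i.d.\ sequence $(\xi_t)_{t\in\mathbb Z}$ with values in a standard Borel space.

\begin{definition}
A \emph{one-sided representation} of $X$ consists of a noise $\xi$ and a measurable map $f$ such that $(f(\xi_{\le t}))_{t\in\mathbb Z}$ has the law of $X$. We then identify $X_t$ with $f(\xi_{\le t})$. It is a representation \emph{by innovations} if moreover
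\[
\Law(X_{t+1}\mid\xi_{\le t})=\Law(X_{t+1}\mid X_{\le t}).
\]
A \emph{two-sided representation} is defined like a one-sided one, except that $X_t=f((\xi_{t+i})_{i\in\mathbb Z})$.
\end{definition}

For example, a solution of a recursion $X_t=\phi(X_{<t},\xi_t)$ that is a function of $\xi_{\le t}$ is represented by innovations.

\subsection{Models and observables}

\begin{definition}
A \emph{model} of $X$ consists of a standard Borel space $E$, a Markov kernel $P$ on $E$, an invariant probability $\pi$ and a Borel map $\obs:E\to[0,1]$, such that $(\obs(S_t))_t$ has the law of $X$ when $S$ is a Markov chain with kernel $P$ and marginals $\pi$. We call such an $S$ a \emph{stationary chain}.
\end{definition}

\begin{example}
In the \emph{canonical model} the state is the past, $S_t=X_{\le t}$. The kernel appends to $x$ a symbol drawn from a fixed version of $\Law(X_1\mid X_{\le0}=x)$, and $\obs$ returns the last symbol. A one-sided representation gives another model, the \emph{noise model}, with $S_t=\xi_{\le t}$ and $\obs=f$.
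\end{example}

\section{Defining a pseudometric through a functional}\label{sec:functional}

We fix a model and give $E$ the topology of Lemma~\ref{lem:topology}. We first construct the pseudometric and then compare it with couplings of two chains. The comparison is known for finite chains~\cite{CvBW12,Moulos21}.

\subsection{The functional and its fixpoint}

For a discount factor $0<c<1$ and a continuous pseudometric $m\le1$, define
\[
\cF_c(m)(x,y)=(1-c)\,|\obs(x)-\obs(y)|+c\,W(m)(P(x),P(y)).
\]
By Section~\ref{sec:ot}, this is again a continuous pseudometric bounded by $1$. The functional $\cF_c$ is monotone and is a $c$-contraction for the supremum norm. Hence the iterates $\cF_c^n(0)$ increase uniformly to a continuous pseudometric $\delta^c$ with
\begin{equation}\label{eq:fix}
\delta^c=\cF_c(\delta^c).
\end{equation}
The iterates, and therefore $\delta^c$, do not depend on the topology chosen.

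\begin{definition}
Let $D(c)=\iint\delta^c(x,y)\,\pi(\dee x)\,\pi(\dee y)$. The model is \emph{forgetful} if $D(c)\to0$ as $c\to1$.
\end{definition}

\subsection{Comparison with couplings}

\begin{lemma}\label{lem:necessary}
Let $\xi$ be a noise and let $S_t=h(\xi_{\le t})$, with $h$ measurable, be a stationary chain such that $\Law(S_{t+1}\mid\xi_{\le t})=P(S_t)$. Then the model is forgetful.
\end{lemma}

\begin{proof}
Let $\xi'$ agree with $\xi$ at positive times and be an independent copy of it at the other times. Put $S'_t=h(\xi'_{\le t})$ and $d_k=\E|\obs(S_k)-\obs(S'_k)|$. For $k\ge0$, the conditional law of $(S_{k+1},S'_{k+1})$ given $(\xi,\xi')_{\le k}$ is a coupling of $P(S_k)$ and $P(S'_k)$. So~\eqref{eq:fix} gives
\[
\E\,\delta^c(S_k,S'_k)\le(1-c)\,d_k+c\,\E\,\delta^c(S_{k+1},S'_{k+1}).
\]
Since $S_0$ and $S'_0$ are independent, $D(c)\le\sum_{k\ge0}(1-c)c^kd_k$. Finally,
\[
d_k\le2\,\E\big|\obs(S_k)-\E[\obs(S_k)\mid\xi_{[1,k]}]\big| ,
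\]
which tends to $0$ by stationarity and martingale convergence.
\end{proof}

\begin{lemma}\label{lem:markov}
For every $c$ there is a measurable map $\psi_c:E^3\times[0,1]\to E$ with the following properties.
\begin{enumerate}
\item If $y'\sim P(y)$ and $V$ is an independent uniform variable, then $\psi_c(x,y,y',V)\sim P(x)$.
\item Let a stationary chain $(R_k)_{k\ge0}$, a state $S_0\sim\pi$ and uniform variables $V_1,V_2,\dots$ be independent. Put $S_{k+1}=\psi_c(S_k,R_k,R_{k+1},V_{k+1})$. Then $S$ is a stationary chain and
\[
\sum_{k\ge0}(1-c)c^k\,\E|\obs(S_k)-\obs(R_k)|=D(c).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose measurably a coupling $\gamma_{x,y}$ of $P(x)$ and $P(y)$ that is optimal for $\delta^c$. Let $\psi_c(x,y,y',\cdot)$ realize the conditional law of its first coordinate given that the second is $y'$. This gives the first property. In the second, $(S,R)$ is a Markov chain with kernel $\gamma$ started from $\pi\otimes\pi$. By~\eqref{eq:fix},
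\[
\E\,\delta^c(S_k,R_k)=(1-c)\,\E|\obs(S_k)-\obs(R_k)|+c\,\E\,\delta^c(S_{k+1},R_{k+1}),
\]
and we iterate this identity.
\end{proof}

\section{Corresponding representations}\label{sec:representations}

Lemma~\ref{lem:markov} lets a chain follow an independent reference. If the reference is produced from noise, then the chain is close to a function of that noise. We repeat this step so that the resulting functions form a Cauchy sequence. The plan of successive approximation is the one familiar from Ornstein theory~\cite{Shields96}. The point here is that no step reads the future of the noise.

\subsection{Trackers and simulators}

For use in Section~\ref{sec:trajectories}, we allow the follower to see an initial piece of the reference in advance.

\begin{definition}
Let $R$, $S_0$ and $V$ be as in Lemma~\ref{lem:markov}. A \emph{tracker} with \emph{look-ahead} $L\ge0$ is a sequence of measurable maps $\Psi_k$ such that $S_0$ and the variables
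\[
S_k=\Psi_k\big(S_0,\,R_{[0,\max(k,L)]},\,V_{[1,k]}\big),\qquad k\ge1,
\]
form a stationary chain. Its \emph{$c$-cost} is $\sum_{k\ge0}(1-c)c^k\,\E|\obs(S_k)-\obs(R_k)|$. The model is \emph{trackable} if, for every $\eps>0$ and every integer $K\ge1$, there are $c$, $L$ and a tracker with look-ahead $L$ and $c$-cost at most $\eps$, such that $c^{K+L}\ge1-\eps$.
\end{definition}

We call the tracker of Lemma~\ref{lem:markov} the \emph{Markov tracker}. It has look-ahead $0$ and $c$-cost $D(c)$, so a forgetful model is trackable by Markov trackers.

\begin{definition}
Let $\xi$ be a noise and let $U_0,U_1,\dots$ be independent uniform variables, independent of $\xi$, which we call \emph{hidden}. A \emph{simulator} consists of
\begin{itemize}
\item measurable maps $\Phi_k$ such that $S_k=\Phi_k(\xi_{[1,k]},U_{[0,k]})$, $k\ge0$, is a stationary chain;
\item a \emph{decoder} $f_t=f(\xi_{(t-w,t]})\in[0,1]$, where $f$ is measurable and $w$ is finite.
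\end{itemize}
Its \emph{error} is $\limsup_{k\to\infty}\E|\obs(S_k)-f_k|$. It is \emph{immersed} if $\Law(S_{k+1}\mid\xi_{[1,k]},U_{[0,k]})=P(S_k)$ for all $k$.
\end{definition}

Running the chain on the hidden variables alone, with a constant noise and the decoder $0$, gives an immersed simulator of error at most $1$.

\subsection{Improving a simulator}

\begin{lemma}\label{lem:step}
Suppose that the model is trackable. Consider a simulator with noise $\xi$, decoder $f$ and error $e$, and let $\eps>0$. There is a simulator with noise $\xi'=(\xi,\eta)$, where $\eta$ is a noise independent of $\xi$, whose error is at most $2\eps$ and whose decoder $f'$ satisfies
\[
\E|f'_0-f_0|\le e+3\eps .
\]
If the given simulator is immersed and the model is forgetful, the new simulator can be taken immersed.
\end{lemma}

\begin{proof}
Choose $K\ge w$ such that $\E|\obs(S_k)-f_k|\le e+\eps$ for all $k\ge K$. Choose $c$, $L$ and a tracker $\Psi$ of $c$-cost at most $\eps$, with $c^{K+L}\ge1-\eps$. In the forgetful case, take a Markov tracker.

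\emph{The new noise.} Let $\eta_t=(B_t,U_t,A_t)$ have three independent components. The first is a bit with $\Prob(B_t=1)=1-c$. The second is uniform. The third is a copy of the initial input $(\xi_{[1,L]},U_{[0,L]})$ of the given simulator.

For each time $\tau$ we define a reference $(R^\tau_k)_{k\ge0}$ by running the maps $\Phi_k$ on the following input: the entries of index at most $L$ are read from $A_\tau$, and the entry of index $i>L$ is $(\xi_{\tau+i},U_{\tau+i})$. Then $R^\tau$ is a stationary chain, and $R^\tau_{[0,\max(k,L)]}$ is a function of $\xi'_{[\tau,\tau+k]}$.

\emph{The new chain.} The new hidden variable of index $0$ provides a state $S'_0\sim\pi$ and an independent copy of $A_0$, which is used in place of $A_0$ in $R^0$. The other hidden variables are $V_1,V_2,\dots$. Call $0$, and every $t\ge1$ with $B_t=1$, a \emph{restart}. For $t\ge1$, let $\tau$ be the last restart strictly before $t$ and put
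\[
S'_t=\Psi_{t-\tau}\big(S'_\tau,\,R^\tau_{[0,\max(t-\tau,L)]},\,V_{(\tau,t]}\big).
\]
This is a function of $\xi'_{[1,t]}$ and of the hidden variables of index at most $t$.

Condition on the whole sequence $B$ and let $\tau$ be a restart. The path $S'_{[0,\tau]}$ depends only on $S'_0$, on $(\xi,U,V)_{[1,\tau]}$ and on the $A_s$ with $s<\tau$. It is therefore independent of $(R^\tau,V_{>\tau})$. By induction over the restarts, $S'$ is a stationary chain. Moreover, up to and including the next restart, $(S'_{\tau+k},R^\tau_k)_k$ has the joint law prescribed by the tracker.

\emph{The new decoder.} Choose $w'$ with $c^{w'}\le\eps$. At time $t$, let $\tau=\max\{s\le t:B_s=1\}$ and call $t-\tau$ the \emph{age}. The age equals $k$ with probability $(1-c)c^k$. Put $f'_t=\obs(R^\tau_{t-\tau})$ if the age is less than $w'$, and $f'_t=0$ otherwise. This is a fixed function of $\xi'_{(t-w',t]}$. For $t\ge w'$, conditioning on the age bounds $\E|\obs(S'_t)-f'_t|$ by the $c$-cost of the tracker plus $c^{w'}$. So the new error is at most $2\eps$.

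Suppose that the age is $k$, with $K+L\le k<w'$. Then $\xi_{(t-w,t]}$ consists of the noise entries of indices $k-w+1,\dots,k$ in the input of $R^\tau$, because these indices exceed $L$. The conditional expectation of $|f'_t-f_t|$ is thus $\E|\obs(S_k)-f_k|\le e+\eps$. The other ages have total probability at most $(1-c^{K+L})+c^{w'}\le2\eps$. This proves the bound on $\E|f'_0-f_0|$.

\emph{Immersion.} Suppose that the given simulator is immersed and the tracker is Markov, so that $L=0$. Condition on $\xi'_{[1,t]}$ and on the hidden variables of index at most $t$. Let $\tau$ be the last restart not after $t$, and let $k=t-\tau$. The pair $(\xi_{t+1},U_{t+1})$ is independent of the conditioning, so $R^\tau_{k+1}$ has conditional law $P(R^\tau_k)$. By the first part of Lemma~\ref{lem:markov}, $S'_{t+1}=\psi_c(S'_t,R^\tau_k,R^\tau_{k+1},V_{t+1})$ has conditional law $P(S'_t)$.
\end{proof}

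\subsection{Passing to the limit}

\begin{proposition}\label{prop:limit}
If $X$ has a trackable model, then it has a one-sided representation. If its canonical model is forgetful, then it has a representation by innovations.
\end{proposition}

\begin{proof}
Start from the trivial simulator and apply Lemma~\ref{lem:step} with $\eps=2^{-n}$ at step $n$. We obtain independent noises $\eta^1,\eta^2,\dots$ and simulators with noise $(\eta^1,\dots,\eta^n)$, chain $S^n$, decoder $f^n$ and error at most $2^{1-n}$. Also $\sum_n\E|f^{n+1}_0-f^n_0|<\infty$.

Let $\xi_t=(\eta^n_t)_{n\ge1}$. Then $f^n_t$ converges in $L^1$ to $\tilde X_t=f(\xi_{\le t})$ for a measurable $f$, and
\begin{equation}\label{eq:close}
\lim_{n\to\infty}\ \limsup_{k\to\infty}\ \E|\obs(S^n_k)-\tilde X_k|=0 .
\end{equation}
The process $\tilde X$ is stationary, and each $(\obs(S^n_k))_{k\ge0}$ has the law of $X_{\ge0}$. Applying~\eqref{eq:close} to finitely many consecutive times shows that $\tilde X$ has the law of $X$.

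Now suppose that the model is canonical and forgetful, and take all the simulators immersed. Let $h$ be continuous on $[0,1]$ and put $\hat h(x)=\int h\circ\obs\ \dee P(x)$. Let $G_0$ be a function, bounded by $1$, of finitely many $\eta^i_t$ with $t\le0$, and let $G_k$ be its shift by $k$. For $n$ and $k$ large, immersion gives
\[
\E\big[\big(h(\obs(S^n_{k+1}))-\hat h(S^n_k)\big)G_k\big]=0 .
\]
Given $\eps>0$, choose a continuous function $\phi$ of the last $m$ symbols, for some $m$, with $\|\hat h-\phi\|_{L^1(\pi)}\le\eps$. Replacing $\hat h$ by $\phi$ changes the expectation by at most $\eps$. The last $m$ symbols of $S^n_k$ are $\obs(S^n_{k-m+1}),\dots,\obs(S^n_k)$. So~\eqref{eq:close} yields
\[
\big|\E[(h(\tilde X_1)-\phi(\tilde X_{\le0}))G_0]\big|\le\eps .
\]
Since $\tilde X_{\le0}\sim\pi$, we may replace $\phi$ by $\hat h$ at the cost of another $\eps$. As $\eps$ and $G_0$ are arbitrary, $\E[h(\tilde X_1)\mid\xi_{\le0}]=\hat h(\tilde X_{\le0})$, which is the innovation property.
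\end{proof}

\begin{theorem}\label{thm:criterion}
Let $X$ be a stationary process.
\begin{enumerate}
\item $X$ has a one-sided representation by innovations if and only if its canonical model is forgetful.
\item $X$ has a one-sided representation if and only if it has a forgetful model.
\end{enumerate}
\end{theorem}

\begin{proof}
Both conditions are sufficient by Proposition~\ref{prop:limit}. For necessity, apply Lemma~\ref{lem:necessary} to the canonical model in the first case and to the noise model in the second.
\end{proof}

\begin{remark}
If $X$ is Markov, the kernel of the canonical model can be chosen to depend on the last symbol only, and then so does $\delta^c$. The first criterion is then a condition on the transition kernel and the stationary law of $X$. It is a necessary and sufficient condition in the setting of~\cite{Rosenblatt60,Hanson63}, for an arbitrary standard Borel state space.
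\end{remark}

\section{Another approach through trajectories}\label{sec:trajectories}

The functional $\cF_c$ compares two pasts one transition at a time. Absolute regularity compares the laws of entire future trajectories. Recall that $X$ is \emph{absolutely regular} if
\[
\beta(n)=\E\,\big\|\Law(X_{>n}\mid X_{\le0})-\Law(X_{>n})\big\|\longrightarrow0 .
\]
The usual coupling of an absolutely regular process with an independent copy~\cite{Berbee79} reads the whole future of that copy. We show that on a countable alphabet a bounded look-ahead is enough.

\subsection{Coupling trajectories letter by letter}

Let $A$ be countable. For a law $\nu$ on $A^{\mathbb N}$ and a finite word $v$, let $\nu(v)$ be the mass of the sequences that begin with $v$.

\begin{lemma}\label{lem:online}
Let $\tilde\nu$ and $\nu$ be laws on $A^{\mathbb N}$, let $0<\theta<1$ and let $\tilde Z\sim\tilde\nu$. One can construct $Z\sim\nu$, with $Z_k$ a function of $\tilde Z_{[1,k]}$ and of $k$ auxiliary independent uniform variables, such that
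\[
\Prob(Z\ne\tilde Z)\le\theta+\|\tilde\nu-\nu\|/\theta .
\]
The construction is measurable in $(\tilde\nu,\nu)$.
\end{lemma}

\begin{proof}
Call a word \emph{safe} if all its prefixes $u$, the word itself included, satisfy $\nu(u)\ge(1-\theta)\tilde\nu(u)$. Put $q(v)=(1-\theta)\tilde\nu(v)$ if $v$ is safe and $q(v)=0$ otherwise. Then $r=\nu-q$ is non-negative.

Start in \emph{copy mode} with probability $1-\theta$, independently of $\tilde Z$. Suppose that a word $v$ of length $k$ has been output. If we are in copy mode and $v\tilde Z_{k+1}$ is safe, output $\tilde Z_{k+1}$. Otherwise leave copy mode for good, and output a letter $a$ with probability proportional to $r(va)$.

The probability of having output $v$ and being in copy mode is $q(v)$. Assume inductively that $v$ is output with probability $\nu(v)$. The probability of outputting $v$ and not copying the next letter is then $\nu(v)-\sum_aq(va)=\sum_ar(va)$. Hence $va$ is output with probability $q(va)+r(va)=\nu(va)$. So $Z\sim\nu$.

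Let $C$ be the set of sequences with an unsafe prefix. It is the disjoint union of the cylinders of the minimal unsafe words, so $\nu(C)\le(1-\theta)\tilde\nu(C)$. This gives $\theta\,\tilde\nu(C)\le\|\tilde\nu-\nu\|$. Finally, $Z=\tilde Z$ if we start in copy mode and $\tilde Z\notin C$.
\end{proof}

\subsection{Absolutely regular processes}

\begin{lemma}\label{lem:trackable}
If $X$ is absolutely regular with values in a countable set $A\subset[0,1]$, then its canonical model is trackable.
\end{lemma}

\begin{proof}
We restrict the canonical model to pasts with letters in $A$. Fix $n\ge1$. Let $\mu$ be the law of $X_{>n}$. Let $\nu_x$ and $\mu_x$ be the laws of $X_{>0}$ and of $X_{>n}$ given $X_{\le0}=x$.

For $m\ge1$, let $\kappa_m(x,y;\cdot)$ be the law of the \emph{gap} $X_{[1,n]}$ given $X_{\le0}=x$ and $X_{(n,n+m]}=y_{[1,m]}$, extended arbitrarily to null sets. Define $\kappa_\infty$ in the same way, conditioning on all of $X_{>n}=y$. Writing a trajectory as a gap $z$ followed by $y$, we have $\nu_x=\mu_x(\dee y)\,\kappa_\infty(x,y;\dee z)$. Put
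\[
\tilde\nu_x=\mu(\dee y)\,\kappa_m(x,y;\dee z).
\]
Comparing both laws with $\mu_x(\dee y)\,\kappa_m(x,y;\dee z)$ gives
\[
\int\|\tilde\nu_x-\nu_x\|\,\pi(\dee x)\le\beta(n)+\E\,\|\kappa_m(X_{\le0},X_{>n})-\kappa_\infty(X_{\le0},X_{>n})\| .
\]
The gap takes countably many values. By martingale convergence and Scheff\'e's lemma, the last term tends to $0$ as $m\to\infty$. Given $\theta\in(0,1)$, we can therefore choose $n$ and then $m$ so that the left-hand side is at most $\theta^2$.

We now define a tracker with look-ahead $L=n+m$. Let $S_0=x$, and let $X^*_k=\obs(R_k)$ be the letters of the reference. Draw $\tilde Z_{[1,n]}$ from $\kappa_m(x,X^*_{>n};\cdot)$, which requires only $R_{[0,L]}$, and put $\tilde Z_k=X^*_k$ for $k>n$. Given $S_0=x$, the sequence $\tilde Z$ has law $\tilde\nu_x$. Apply Lemma~\ref{lem:online}, with fresh auxiliary variables, to obtain $Z\sim\nu_x$. Let $S_k$ be $x$ followed by $Z_{[1,k]}$.

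This is a tracker, and $\Prob(Z\ne\tilde Z)\le2\theta$. Its $c$-cost is thus at most $1-c^{n+1}+2\theta$. It does not depend on $c$, so we may first choose $\theta$ small and then $c$ as close to $1$ as required.
\end{proof}

Together with Proposition~\ref{prop:limit}, this proves the following.

\begin{theorem}\label{thm:beta}
Every absolutely regular stationary process on a countable alphabet has a one-sided representation.
\end{theorem}

\section{Processes without a one-sided representation}\label{sec:negative}

We build processes that display check values of their own past and future, at infinitely many scales. In a one-sided representation, a long block of the future is mostly decided by noise that arrives after its check value has been displayed. The block must then be adjusted to fit the check, and the adjustment depends on the past. So any uncertainty about the past is passed on to the block, which belongs to the past of a check at the next smaller scale. Uncertainty therefore travels down from arbitrarily large scales, and the noise never determines the process.

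An induction over scales also underlies the non-standard filtrations of~\cite{Vershik95,Smorodinsky98}. Here it has to work for every filtration that the noise might generate.

\subsection{Cascades}

For $k\ge1$, put $\ell_k=7^k$, $F_k=4^{\ell_k}$ and $\Gamma_k=\{0,1\}^{7\ell_k}$, so that $F_{k+1}=F_k^7$. Let
\[
g_k:\{0,1\}^{3F_{k+1}}\times\{0,1\}^{F_k}\to\Gamma_k
\]
be given by Lemma~\ref{lem:extractor}, and let $I_k=(-3F_k,-F_k]$.

\begin{definition}\label{def:cascade}
Let $X$ be stationary, and suppose that some fixed function $Y_t$ of $X_t$ is a sequence of independent fair bits. A \emph{cascade} consists of the following data for each $k\ge1$: a finite-valued function $\omega_k$ of $X_{I_k}$ that determines $Y_{I_k}$, a set of times $T_k\subset(-3F_k,-2F_k]$, and random variables $a_\tau\in\{0,1\}^{3F_{k+1}}$ and $p_\tau,q_\tau\in\Gamma_k$ for $\tau\in T_k$. Writing $y_\tau=Y_{(\tau,\tau+F_k]}$, we require that:
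\begin{enumerate}
\item $a_\tau$ and $p_\tau$ are functions of $X_{\le\tau}$;
\item $\omega_{k+1}$ is a function of $a_\tau$, and $q_\tau$ is a function of $\omega_k$;
\item almost surely, for all large $k$, some $\tau\in T_k$ satisfies
\begin{equation}\label{eq:check}
g_k(a_\tau,y_\tau)=p_\tau+q_\tau .
\end{equation}
\end{enumerate}
\end{definition}

Note that $y_\tau$ is also a function of $\omega_k$.

\begin{proposition}\label{prop:cascade}
A process with a cascade has no one-sided representation.
\end{proposition}

\begin{proof}
Suppose that $X_t=f(\xi_{\le t})$, and let $\cG_t=\sigma(\xi_{\le t})$.

\emph{Step 1: good events.} Choose $w$ and bits $Y^*_t=f^*(\xi_{(t-w,t]})$ with $\Prob(Y_0\ne Y^*_0)<1/200$. Let $G_k$ be the event that~\eqref{eq:check} holds for some $\tau\in T_k$ and that $Y_t\ne Y^*_t$ for at most $F_k/64$ times $t\in I_k$. Then $G_k\in\cG_{-F_k}$.

Since $I_k\subset(-3F_k,0]$ and $3/200<1/64$, Birkhoff's theorem and the third condition of Definition~\ref{def:cascade} show that almost surely $G_k$ holds for all large $k$. Put $G_{\ge k}=\bigcap_{j\ge k}G_j$, and fix $k_0$ such that
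\[
\Prob(G_{\ge k_0})>1/2,\qquad w\le F_{k_0}/64 .
\]

\emph{Step 2: guessing probabilities.} Fix $n\ge1$ and let $\cH=\sigma(\xi_{>-n})$. Define
\[
\theta_k=\sup_{\hat\omega}\ \Prob(\omega_k=\hat\omega,\ G_{\ge k}),
\]
where $\hat\omega$ runs over the $\cH$-measurable variables with values in the range of $\omega_k$. We claim that
\begin{equation}\label{eq:recursion}
\theta_k\le F_k\big(F_k^{-3}+4F_k^4\,\theta_{k+1}+2^{-F_k/4}\big)\qquad(k\ge k_0).
\end{equation}

Write $F=F_k$ and fix $\hat\omega$ and $\tau\in T_k$. Let $\hat y$ and $\hat q$ be obtained from $\hat\omega$ by the maps that give $y_\tau$ and $q_\tau$ from $\omega_k$. Let $y^*$ be the word $Y^*_{(\tau,\tau+F]}$ with its first $w$ letters replaced by $0$. It is a function of $\xi_{>\tau}$. On $G_k$, the Hamming distance satisfies $d(y_\tau,y^*)\le F/32$.

Call $y\in\{0,1\}^F$ \emph{heavy} if $\Prob(d(y,y^*)\le F/32)>2^{-F/2}$. The sum of these probabilities over all $y$ is the size of a Hamming ball of radius $F/32$. This size is at most $2^{F/4}$, because the binary entropy of $1/32$ is less than $1/4$. So there are at most $2^{3F/4}$ heavy words. As $y_\tau$ is uniform,
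\begin{equation}\label{eq:heavy}
\Prob(y_\tau\text{ is heavy})\le2^{-F/4}.
\end{equation}

Let $\cH_\tau=\sigma(\xi_{(-n,\tau]})$, which is trivial if $\tau\le-n$. Define two random sub-probability measures by
\begin{align*}
\sigma(a,p)&=\Prob\big(a_\tau=a,\ p_\tau=p,\ G_{\ge k+1}\mid\cH_\tau\big),\\
\rho(y,q)&=\Prob\big(\hat y=y,\ \hat q=q,\ d(y,y^*)\le F/32\mid\cH_\tau\big)\,\mathbf 1_{\{y\text{ not heavy}\}} .
\end{align*}
The events in the first line belong to $\cG_\tau$, since $-F_{k+1}\le\tau$. Those in the second belong to $\cH_\tau\vee\sigma(\xi_{>\tau})$. The two families are therefore conditionally independent given $\cH_\tau$.

Since $y^*$ is independent of $\cH_\tau$, we have $\rho(\{y\}\times\Gamma_k)\le2^{-F/2}$ for all $y$. Let $s=\max_a\sigma(\{a\}\times\Gamma_k)$. A maximizer can be chosen $\cH_\tau$-measurable, hence $\cH$-measurable. Because $a_\tau$ determines $\omega_{k+1}$, it yields a guess for $\omega_{k+1}$, and so $\E s\le\theta_{k+1}$.

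Suppose that $\omega_k=\hat\omega$, that $G_{\ge k}$ holds, that~\eqref{eq:check} holds at $\tau$, and that $y_\tau$ is not heavy. Then $G_{\ge k+1}$ holds, $\hat y$ is not heavy, $d(\hat y,y^*)\le F/32$ and $g_k(a_\tau,\hat y)=p_\tau+\hat q$. By conditional independence and Lemma~\ref{lem:extractor}, this has probability at most
\[
\E\big[(\sigma\otimes\rho)\{g_k(a,y)=p+q\}\big]\le F^{-3}+4F^4\theta_{k+1}.
\]
On $G_k$, equation~\eqref{eq:check} holds for at least one of the at most $F$ times $\tau\in T_k$. Adding~\eqref{eq:heavy} and summing over $\tau$ proves~\eqref{eq:recursion}.

\emph{Step 3: descent.} If $F_k\ge n$, then $\omega_k$ is independent of $\cH$ and determines $2F_k$ fair bits. So $\theta_k\le2^{-2F_k}\le1/F_k$. If $k\ge k_0$ and $\theta_{k+1}\le1/F_{k+1}=F_k^{-7}$, then~\eqref{eq:recursion} gives
\[
\theta_k\le5F_k^{-2}+F_k\,2^{-F_k/4}\le1/F_k ,
\]
because $F_k\ge2^{14}$. By downward induction, $\theta_{k_0}\le1/F_{k_0}$, and this holds for every $n$.

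However, $\omega_{k_0}$ is a finite-valued function of the noise. As $n\to\infty$, it can be guessed from $\xi_{>-n}$ with probability tending to $1$. So $\theta_{k_0}$ tends to $\Prob(G_{\ge k_0})>1/2$, a contradiction.
\end{proof}

\subsection{A finite alphabet}

\begin{theorem}\label{thm:finite}
There is a stationary process on a finite alphabet that is finitarily isomorphic to fair coin tossing and has no one-sided representation.
\end{theorem}

\begin{proof}
Let $Y$ be a sequence of independent fair bits. Say that a \emph{$k$-frame} ends at $\tau$ if $Y_{[\tau-\ell_k-1,\tau]}$ is the word $01^{\ell_k}0$. The runs of ones of different frames are disjoint. Define $N_t\in\{0,1\}^7$ by
\[
N_{[\tau-\ell_k,\tau)}=g_k\big(Y_{(\tau-3F_{k+1},\tau]},\ Y_{(\tau,\tau+F_k]}\big)
\]
whenever a $k$-frame ends at $\tau$, and by $N_t=0$ at all other times. Put $X_t=(Y_t,N_t)$. Almost surely each $X_t$ is determined by a finite window of $Y$, and $Y$ is recovered by projection. This is the required isomorphism.

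For the cascade, take $T_k=(-3F_k,-2F_k]$ and
\[
\omega_k=Y_{I_k},\qquad a_\tau=Y_{(\tau-3F_{k+1},\tau]},\qquad p_\tau=N_{[\tau-\ell_k,\tau)},\qquad q_\tau=0 .
\]
The first two conditions of Definition~\ref{def:cascade} hold because $I_{k+1}\subset(\tau-3F_{k+1},\tau]$. Equation~\eqref{eq:check} holds whenever a $k$-frame ends at $\tau$. By considering disjoint windows, the probability that no $k$-frame ends in $T_k$ is at most
\[
\exp\big(-2^{-\ell_k-2}\,\lfloor4^{\ell_k}/(\ell_k+2)\rfloor\big).
\]
This is summable, so the Borel--Cantelli lemma gives the third condition. Proposition~\ref{prop:cascade} applies.
\end{proof}

\subsection{An uncountable alphabet}

By Theorem~\ref{thm:beta}, the last process is not absolutely regular. With an uncountable alphabet we can hide the dependence completely. We split each check value into additive shares, one for each time in its range, so that deleting any single time erases it.

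\begin{theorem}\label{thm:dependent}
There is a real-valued stationary process with a two-sided representation, for which $X_{<0}$ and $X_{>0}$ are independent, and which has no one-sided representation.
\end{theorem}

\begin{proof}
Let $Y$ be a sequence of independent fair bits. For $k\ge1$ and $o\in\mathbb Z$, let $J_{k,o}=[o-3F_{k+1},\,o-F_k]$. We attach a \emph{share} $V^{k,o}_t\in\Gamma_k$ to each time $t\in J_{k,o}$. All shares except the leftmost one of each interval are uniform, and they are independent of each other and of $Y$. We call these shares, and the bits $Y_t$, the \emph{free} variables. Put
\[
q_{k,o}=\sum_{t\in(o-2F_k,\,o-F_k]}V^{k,o}_t,\qquad\omega_{k,o}=\big(Y_{(o-3F_k,\,o-F_k]},\ q_{k,o}\big).
\]
These involve free variables only. We regard $\omega_{k,o}$ as a word of $3F_k$ bits by padding it with zeros. The leftmost share of $J_{k,o}$ is defined by
\begin{equation}\label{eq:shares}
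\sum_{t\in J_{k,o}}V^{k,o}_t=g_k\big(\omega_{k+1,o},\ Y_{(o-2F_k,\,o-F_k]}\big).
\end{equation}
It is a function of free variables attached to times in $J_{k,o}$. Let $X_t$ consist of $Y_t$ and of all the shares attached to $t$, indexed by $(k,o-t)$. This is a stationary process with a two-sided representation. Its alphabet is a countable product of finite sets, which we embed in $[0,1]$.

For the cascade, take $T_k=\{\tau\}$ with $\tau=-2F_k$, and
\[
\omega_k=\omega_{k,0},\qquad a_\tau=\omega_{k+1,0},\qquad p_\tau=\sum_{t\in J_{k,0},\ t\le\tau}V^{k,0}_t,\qquad q_\tau=q_{k,0}.
\]
The first two conditions of Definition~\ref{def:cascade} are immediate, and~\eqref{eq:check} is~\eqref{eq:shares}. So there is no one-sided representation.

It remains to prove independence. Say that $(k,o)$ \emph{straddles} if $\min J_{k,o}<0\le\max J_{k,o}$. Condition on $Y_0$ and on all free variables attached to non-zero times. The leftmost share of a straddling pair $(k,o)$ then equals $V^{k,o}_0$ plus a function of $V^{k+1,o}_0$. This function is constant if the latter share is not free or does not exist.

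List any finite family of straddling pairs in order of non-increasing $k$. The free uniform variable $V^{k,o}_0$ does not occur in the leftmost share of any earlier pair in the list. Hence the leftmost shares of the straddling pairs are independent and uniform, and they are independent of the variables on which we conditioned.

Now $X_{<0}$ is a function of these leftmost shares and of the free variables at negative times. On the other hand, $X_{>0}$ is a function of the free variables at positive times. So the two are independent.
\end{proof}

\section{Conclusion}

For finite alphabets we now have the implications
\[
\text{absolutely regular}\ \Longrightarrow\ \text{one-sided representation}\ \Longrightarrow\ \text{very weak Bernoulli},
\]
and the second cannot be reversed. Wiener's conjecture therefore fails even after the obstruction found by Ornstein theory is removed. For real-valued processes, even $1$-dependence does not give a one-sided representation.

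For representations by innovations, the right criterion is $D(c)\to0$, where $D(c)$ is the mean of the fixpoint of $\cF_c$ on the space of pasts. For general one-sided representations, the criterion of Theorem~\ref{thm:criterion} quantifies over models, and we do not have one stated in terms of the canonical model alone.

We have not decided whether the representation in Theorem~\ref{thm:beta} can be taken by innovations. Our construction also uses a noise of infinite entropy and gives no rate at which $f$ forgets its remote arguments. It would be useful to know which rates follow from a given decay of $D(c)$ or of $\beta(n)$.

\appendix

\section{Proofs for Section~\ref{sec:background}}\label{app}

\subsection{Making a kernel continuous}

\begin{proof}[Proof of Lemma~\ref{lem:topology}]
We use two facts from~\cite[Section~13]{Kechris95}. A Borel map from a Polish space to a second countable space becomes continuous for some finer Polish topology with the same Borel sets. An increasing sequence of Polish topologies with the same Borel sets generates a Polish topology with those Borel sets.

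Choose a Polish topology $\mathcal T_0$, with the given Borel sets, that makes $\obs$ continuous. Given $\mathcal T_n$, choose $\mathcal T_{n+1}\supset\mathcal T_n$ so that $x\mapsto P(x)$ is continuous from $\mathcal T_{n+1}$ to the weak topology defined by $\mathcal T_n$. Let $\mathcal T$ be generated by all the $\mathcal T_n$.

Every $O\in\mathcal T$ is an increasing union of sets $O_n\in\mathcal T_n$. Hence $x\mapsto P(x,O)=\sup_nP(x,O_n)$ is lower semi-continuous for $\mathcal T$. By the portmanteau theorem, $x\mapsto P(x)$ is weakly continuous for $\mathcal T$.
\end{proof}

\subsection{Two-source extractors}

\begin{proof}[Proof of Lemma~\ref{lem:extractor}]
Put $K=4F^4$, $m=2^{F/2}$ and $\alpha=F^{-3}$. Then $\alpha Km=4Fm$ and $\alpha|\Gamma|=2^\ell$. A \emph{configuration} consists of $K$ distinct words $a_i\in\{0,1\}^M$ with labels $p_i\in\Gamma$, and of $m$ distinct words $y_j\in\{0,1\}^F$ with labels $q_j\in\Gamma$. Since $F\ge2^{14}$ and $7\ell\le F$, the base-two logarithm of the number of configurations is at most
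\[
K(M+7\ell)+m(F+7\ell)\le16F^{11}+2Fm<4Fm .
\]

Choose $g$ uniformly at random. For a given configuration, the $Km$ events $g(a_i,y_j)=p_i+q_j$ are independent and have probability $1/|\Gamma|$. The probability that at least $\alpha Km$ of them occur is at most
\[
\binom{Km}{\alpha Km}\,|\Gamma|^{-\alpha Km}\le\Big(\frac{e}{\alpha|\Gamma|}\Big)^{\alpha Km}\le2^{-4Fm}.
\]
So there is a map $g$ for which, in every configuration, the proportion of pairs $(i,j)$ with $g(a_i,y_j)=p_i+q_j$ is less than $\alpha$.

Now let $\sigma$ and $\rho$ be as in the statement. Fewer than $K$ words $a$ have $\sigma(\{a\}\times\Gamma)>1/K$, and their total mass is at most $Ks$. Remove them, and call the remaining measure $\sigma'$.

For any non-negative function $\phi(a,p)$, the integral $\int\phi\,\dee\sigma'$ is at most the average of $\max_p\phi(a,p)$ over the $K$ words $a$ where this maximum is largest. Thus, for fixed $\rho$, we can only increase $(\sigma'\otimes\rho)\{g(a,y)=p+q\}$ by replacing $\sigma'$ with the uniform measure on $K$ suitable pairs $(a_i,p_i)$ with distinct $a_i$. In the same way we then replace $\rho$ with the uniform measure on $m$ suitable pairs $(y_j,q_j)$ with distinct $y_j$. These pairs form a configuration, so the resulting quantity is less than $\alpha$. Adding the removed mass gives the bound $\alpha+Ks$.
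\end{proof}

\end{document}
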